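\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\av}[1]{\left\langle #1 \right\rangle}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\boV}{\mathcal{V}}
\newcommand{\boT}{\mathcal{T}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Polynomial lower bounds for the decay of correlations at the Curie point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove polynomial lower bounds for the time correlations of a
deterministic Hamiltonian system with infinitely many degrees of
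freedom, the classical Heisenberg ferromagnet on $\Z^3$. At the Curie
point, the Green--Kubo integral of the spin current is at least of
order $t^{1/3}$ along a sequence of times, so the autocorrelation of
the current is not integrable. For the current in finite cubes, the
lower bound has the exponent predicted by dynamic scaling. No Markov
structure, noise or ergodic hypothesis is used. The proof combines an
inequality valid for every measure preserving flow with a bound on the
fluctuations of vector observables in reflection positive states.
\end{abstract}

\section{Statement of results}

For a map with a good induced Markov map, lower bounds on the decay of
correlations follow from the operator renewal theory of Sarig
\cite{sarig} and Gou\"ezel \cite{gouezel}, which now also covers many
billiard maps \cite{bmt}. The same question is older in statistical
mechanics. There, transport coefficients are integrals of correlation
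functions, and a long-time tail can make them infinite \cite{aw}. But an
interacting Hamiltonian system in infinite volume comes with no inducing
scheme and no spectral gap, and usually its ergodic properties are
unknown. In this article we prove that nonintegrable tails occur in such
a system, in dimension three.

The role of the renewal equation is played by an elementary inequality.
If $\Phi^t$ is a measurable flow preserving a probability measure, write
$\av{F}$ for the integral of $F$, $\norm{F}$ for its $L^2$ norm,
$\Delta_tF=F\circ\Phi^t-F$, and $\dot F$ for the limit in $L^2$ of
$\Delta_tF/t$ as $t\to0$.

\begin{thm}
\label{thm_flow}
Let $A,Q\in L^2$ be real, and assume that $\dot A$ exists. Let $T>0$ and
$t_j=2^{-j}T$. Then
\[
|\langle\dot A\,Q\rangle|\leq \frac{\norm{\Delta_TA}\norm{Q}}{T}
+\sum_{j\geq1}\frac{\|\Delta_{t_j}A\|\,\|\Delta_{t_j}Q\|}{2t_j}.
\]
\end{thm}

The left side involves no time evolution, and in a Gibbs state it can be
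computed by integration by parts. The right side is small if
correlations decay fast.

We apply this to the Heisenberg ferromagnet. A configuration is a family
of unit vectors $S_x=(S_x^1,S_x^2,S_x^3)\in\Sph$, $x\in\Z^3$. The energy
is $H=-\sum S_x\cdot S_y$, summed over pairs of neighbors $x\sim y$, and
its Hamiltonian flow $\Phi^t$ is
\begin{equation}
\label{flow}
\dot S_x=\sum_{y\sim x}S_y\times S_x .
\end{equation}
It preserves the Gibbs state $\mu_\beta$ at inverse temperature
$\beta>0$, which we take with wired boundary conditions (see Section
\ref{sec_state}). Let $|x|$ be the supremum norm,
$\Lambda_\ell=\{|x|\leq\ell\}$, and
\[
G(x)=\av{S_0^3S_x^3},\qquad \chi_\ell=\sum_{x\in\Lambda_\ell}G(x),
\qquad \chi=\sum_{x\in\Z^3}G(x).
\]
The \emph{Curie point} $\beta_c$ is the smallest $\beta$ for which the
susceptibility $\chi$ is infinite. For $\eta\in[0,1]$, consider the
condition
\begin{equation}
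\label{Heta}
\limsup_{\ell\to\infty}\ \chi_\ell/\ell^{2-\eta}>0. \tag{$H_\eta$}
\end{equation}
We recall in Lemma \ref{lem_simon} why $\beta_c$ exists, and why $(H_1)$
holds whenever $\chi=\infty$. At $\beta_c$, \eqref{Heta} is expected to
hold with $\eta\approx0.04$.

Put $J_{xy}=S_x^1S_y^2-S_x^2S_y^1$. For $x\sim y$, this is the current of
the conserved quantity $S^3$ from $x$ to $y$. With
$\mathcal J_R=|\Lambda_R|^{-1/2}\sum_{x\in\Lambda_R}J_{x,x+e_1}$, the
correlation function and its Green--Kubo integral are
\begin{gather*}
C_R(t)=\av{\mathcal J_R\cdot\mathcal J_R\circ\Phi^t},\\
\sigma_R(t)=\int_0^t\Bigl(1-\frac st\Bigr)C_R(s)\dd s
=\frac1{2t}\norm{\int_0^t\mathcal J_R\circ\Phi^s\dd s}^2 .
\end{gather*}
We will see that $|C_R|\leq1/\beta$. Hence the functions $\sigma_R$ are
uniformly Lipschitz, and have locally uniform limit points $\sigma$ as
$R\to\infty$. When the series
$C(t)=\sum_x\av{J_{0,e_1}\cdot J_{x,x+e_1}\circ\Phi^t}$ converges
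absolutely, it is the limit of $C_R(t)$. The spin conductivity is
$\beta\lim_{t\to\infty}\sigma(t)$, if this limit exists. Our main result
is the following.

\begin{thm}
\label{thm_main}
Let $\sigma$ be any limit point of $\sigma_R$.
\begin{enumerate}
\item If $\chi=\infty$, in particular if $\beta=\beta_c$, then
\[
\limsup_{t\to\infty}\ \sigma(t)/t^{1/3}>0 .
\]
Under \eqref{Heta}, the exponent $1/3$ can be replaced by
$(2-\eta)/(4-\eta)$.
\item If $\chi=\infty$, then
$\max_{s\leq t}\sigma(s)\geq c\,t^{1/3}/(\log t)^2$ for all large $t$.
\item If $2\leq\chi<\infty$, then
$\sup_t\sigma(t)\geq c\sqrt\chi/(\log\chi)^2$.
\end{enumerate}
The constant $c>0$ is uniform for $\beta$ in compact subsets of
$(0,\infty)$.
\end{thm}

\begin{cor}
At the Curie point, a pointwise limit of the functions $C_R$ along a
sequence $R\to\infty$ is neither integrable nor $o(t^{-2/3})$.
\end{cor}

Van Hove's theory of critical slowing down \cite{vanhove} assumes that
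the conductivity stays finite at $\beta_c$. Theorem \ref{thm_main} shows
that this is false for \eqref{flow}, as was predicted by Kawasaki
\cite{kawasaki}. More precisely, dynamic scaling (model J in \cite{hh})
attaches to the length $\ell$ the time $\ell^z$, with $z=(5-\eta)/2$, and
the conductivity $\ell^{(3-\eta)/2}$. This corresponds to a tail
$t^{-2/(5-\eta)}$. We reach exactly this exponent when the size of the
cube is allowed to depend on time.

\begin{thm}
\label{thm_sharp}
Under \eqref{Heta},
\[
\limsup_{t\to\infty}\ t^{-\frac{3-\eta}{5-\eta}}\sup_R\sigma_R(t)>0,
\qquad
\limsup_{t\to\infty}\ t^{\frac{2}{5-\eta}}\sup_R|C_R(t)|>0 .
\]
In particular, at $\beta_c$ and with no hypothesis,
$\sum_x|\av{J_{0,e_1}\cdot J_{x,x+e_1}\circ\Phi^t}|$ is not
$o(t^{-1/2})$.
\end{thm}

The method also applies to the antiferromagnet, under \eqref{Heta} with
$\eta<1$ (Theorem \ref{thm_af}).

These results are one-sided. We prove no upper bound, not even that
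correlations tend to $0$, so the optimality of Theorem \ref{thm_sharp}
remains a prediction. For the total current, Theorem \ref{thm_main} falls
short of the predicted exponent ($1/2$ instead of $3/5$ if $\eta=0$). In
the ordered phase, spin waves give a simpler reason for slow decay. The
case of interest is $\beta=\beta_c$, and the proof does not need to know
whether the transition is continuous.

To our knowledge, no divergence of a transport coefficient at a critical
point had been proved for a deterministic dynamics. Bounding a current
from below by its overlap with slow observables is an idea of Mazur
\cite{mazur}. Quadratic slow observables underlie mode coupling theory,
and were used to bound diffusion constants by Prosen \cite{prosen},
Medenjak, Karrasch and Prosen \cite{mkp} and Doyon \cite{doyon}. The last
paper also treats superdiffusion in dimension one, under clustering
assumptions. For stochastic dynamics, divergences in dimensions one and
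two were proved by resolvent methods \cite{lqsy}, and there are lower
bounds on the dynamic exponent of the Ising model \cite{msw}. The proof
of Theorem \ref{thm_flow} is a dyadic argument in the manner of
L.\,C.~Young \cite{young}. The static inequalities of Section
\ref{sec_prelim} are classical, and we recall their short proofs.

The main obstacle to Theorem \ref{thm_main} is static. The slow
observable has to be summed over all its translates, and at $\beta_c$ the
usual correlation inequalities give no summable bound on its covariances.
The Main Lemma \ref{main_lemma} removes this obstacle: a local observable
that transforms as a vector fluctuates no more than if its distant
translates were independent.

Section \ref{sec_prelim} contains the proof of Theorem \ref{thm_flow} and
the facts we need on the Gibbs state. The main lemma is proved in Section
\ref{sec_lemma}, Theorem \ref{thm_main} in Section \ref{sec_main} and
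Theorem \ref{thm_sharp} in Section \ref{sec_sharp}. Section \ref{sec_af}
deals with the antiferromagnet.

\section{Preliminary results}
\label{sec_prelim}

The constants $c,C>0$ never depend on lengths or times, and are locally
uniform in $\beta$ except where \eqref{Heta} is used. Test functions on
$\Z^3$ are finitely supported. We write
\[
S^\alpha(f)=\sum_xf(x)S_x^\alpha,\qquad
J(\psi)=\sum_{x,i}\psi_i(x)J_{x,x+e_i},
\]
and $\nabla_if(x)=f(x+e_i)-f(x)$.

\subsection{Measure preserving flows}

\begin{proof}[Proof of Theorem \ref{thm_flow}]
Let $U^tF=F\circ\Phi^t$ and $b(t)=\av{(U^t-U^{-t})A\cdot Q}/2t$. Then
$b(t)\to\langle\dot AQ\rangle$ as $t\to0$, and
$|b(T)|\leq\norm{\Delta_TA}\norm Q/T$. The identity
\[
(U^{2t}-U^{-2t})-2(U^t-U^{-t})=-(U^t-I)^*(U^t-U^{-t})(U^t-I)
\]
gives $|b(2t)-b(t)|\leq\norm{\Delta_tA}\norm{\Delta_tQ}/2t$. Sum over
$t=t_j$.
\end{proof}

\begin{cor}
\label{cor_flow}
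Let $a,\theta\in(0,1)$ satisfy $(2-a)(1+\theta)>2$, and let
$\epsilon:(0,\infty)\to[0,\infty)$ be bounded. Assume that, for
arbitrarily large $T$, there are $A$ and $Q$ such that
\[
|\langle\dot AQ\rangle|\geq c/T,\quad \norm Q\leq C,\quad
\norm{\Delta_tA}\leq C\delta(t),\quad
\norm{\Delta_tQ}\leq C\delta(t)^\theta
\]
for $t\leq T$, where $\delta(t)^2=\epsilon(t)(t/T)^{2-a}$. Then
$\limsup_{t\to\infty}\epsilon(t)>0$.
\end{cor}

\begin{proof}
Let $\rho=(2-a)(1+\theta)/2-1>0$. Theorem \ref{thm_flow} gives
\[
c\leq C\epsilon(T)^{1/2}
+C\sum_{j\geq1}2^{-\rho j}\epsilon(2^{-j}T)^{(1+\theta)/2}.
\]
If $\epsilon$ tended to $0$ at infinity, the right side would tend to $0$
as $T\to\infty$, by dominated convergence.
\end{proof}

\subsection{The Gibbs state}
\label{sec_state}

For a finite set $\Lambda\subset\Z^3$, let $\mu_\Lambda^+$ be the Gibbs
measure in $\Lambda$ with $S_x=e_3$ outside $\Lambda$. Let $\boV$ be the
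set of the nine vectors $e_i$ and $e_i\pm e_j$ ($i<j$). For $v\in\boV$,
the orthogonal reflection $\vartheta_v$ in the plane $\{x\cdot v=0\}$
preserves $\Z^3$. Lattice symmetries act on observables by moving the
sites, without rotating the spins. We write $\tau_z$ for the translation
by $z$.

\begin{prop}
\label{prop_state}
The measures $\mu_\Lambda^+$ converge to a Gibbs state $\mu^+$ as
$\Lambda\uparrow\Z^3$. Its average $\mu_\beta$ under the action of $O(3)$
on the spins has the following properties.
\begin{enumerate}
\item It is invariant under $O(3)$ and under all lattice symmetries.
\item \textbf{Reflection positivity:} if $v\in\boV$ and $F$ is a bounded
real function of the spins in $\{x\cdot v\geq0\}$, then
$\av{F\cdot\vartheta_vF}\geq0$.
\item If $P$ is a monomial in the $S_x^\alpha$ and $P'$ a monomial in the
$S_x^{\alpha'}$, with $\alpha\neq\alpha'$, then
\begin{equation}
\label{dunlop}
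0\leq\av{PP'}\leq\av P\av{P'}.
\end{equation}
\item $\norm{J(\psi)}^2\leq\beta^{-1}\norm\psi_2^2$ for every real
$\psi$. In particular $|C_R|\leq1/\beta$.
\end{enumerate}
\end{prop}

Inequality \eqref{dunlop} is due to Dunlop \cite{dunlop} and to Kunz,
Pfister and Vuillermot \cite{kpv}. The monotonicity used below is that of
\cite{kpv,cc}. See \cite{qiu} for another construction of a state with
diagonal reflection positivity, using a magnetic field.

\begin{proof}
Consider a finite ferromagnet, that is, a measure on $(\Sph)^V$ with
density proportional to $\exp\sum K_{xy}S_x\cdot S_y$, where
$K_{xy}\geq0$. Freeze to $e_3$ the spins of a set $W\subset V$, possibly
empty. Write
\[
S_x=(r_x\cos\phi_x,\ r_x\sin\phi_x,\ s_xu_x),\qquad
s_x=\pm1,\quad u_x\in[0,1],\quad r_x=\sqrt{1-u_x^2}.
\]
Given $u$, the signs $s$ form an Ising model with couplings
$K_{xy}u_xu_y$, equal to $+1$ on $W$. The angles $\phi$ form an
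independent plane rotator model with couplings $K_{xy}r_xr_y$. By the
inequalities of Griffiths and Ginibre \cite{ginibre}, the conditional
expectations of $\prod s_x^{k_x}$ and of $\cos\sum n_x\phi_x$ are
nonnegative and nondecreasing in the couplings. The former are also
nondecreasing in $W$.

It follows that the logarithms of both partition functions have
nonnegative mixed derivatives $\partial_{u_x}\partial_{u_y}$, $x\neq y$.
So the law of $u$ satisfies the FKG lattice condition \cite{preston}.
Moreover, this law is stochastically nondecreasing in $W$. Indeed,
freezing one more site $x$ amounts to conditioning on $u_x=1$, and then
multiplying the density by the conditional probability that $s_x=1$,
which is nondecreasing in $u$.

Every polynomial in the spins is a linear combination of polynomials of
the form $F=\prod(S_x^3)^{k_x}\prod r_x^{l_x}e^{in_x\phi_x}$. The
conditional expectation of $F$ is a product $X_W(u)Y(u)$ of two functions
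with values in $[0,1]$. Here $X_W$ is nondecreasing in $u$ and $W$, and
$Y$ is nonincreasing in $u$. Since $X_WY=X_W-X_W(1-Y)$, the expectation
of $F$ is a difference of two bounded nondecreasing functions of $W$.
Hence $\mu_\Lambda^+$ converges, to the same limit along every
exhaustion. This gives (1).

No edge joins $\{x\cdot v>0\}$ to $\{x\cdot v<0\}$. If $\Lambda$ is
symmetric, then, given the spins in the plane, the two sides are
independent under $\mu_\Lambda^+$ and have mirror image laws. So
$\av{F\cdot\vartheta_vF}$ is the expectation of a square. This property
passes to limits and averages, which gives (2).

The $O(3)$-average of $\mu_\Lambda^+$ is the finite ferromagnet, with
$W=\emptyset$, in which the complement of $\Lambda$ is merged into one
vertex. It suffices to prove (3) and (4) for this measure. In (3) we may
take $\alpha=3$ and $\alpha'=1$. The conditional expectations of $P$ and
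$P'$ given $u$ are nonnegative, the first is nondecreasing and the second
is nonincreasing. The FKG inequality gives \eqref{dunlop}.

For (4), fix $u$ and replace $\cos(\phi_y-\phi_x)$ by
$\cos(\phi_y-\phi_x-h\psi_i(x))$ on each edge $y=x+e_i$. The Fourier
coefficients of $e^{K\cos\phi}$ are nonnegative, so the partition
function is maximal at $h=0$. As $J_{xy}=r_xr_y\sin(\phi_y-\phi_x)$, the
sign of its second derivative gives
$\beta^2\av{J(\psi)^2}\leq\beta\norm\psi_2^2$.
\end{proof}

The typical size of the total spin in $\Lambda_\ell$ is
\[
M_\ell=(\ell^3\chi_\ell)^{1/2}.
\]

\begin{lem}
\label{lem_moments}
If $f$ is supported in $\Lambda_{3\ell}$ and $p<\infty$, then
$\norm{S^\alpha(f)}_{L^p}\leq C_p\norm f_\infty M_\ell$.
\end{lem}

\begin{proof}
Cutting the support into a bounded number of pieces, we may assume that
it lies in a box $B$ of diameter at most $\ell$. Monomials in one
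component have nonnegative expectation, so it suffices to treat $f=1_B$
and even $p$. Let $X=S^3(f)$ and $Y=S^1(f)$. Then
$\av{X^2}=\av{Y^2}\leq|B|\chi_\ell$. As in \cite{bricmont}, rotation
invariance and \eqref{dunlop} give
\[
\av{X^{2n+2}}=(2n+1)\av{X^{2n}Y^2}\leq(2n+1)\av{X^{2n}}\av{Y^2}.\qedhere
\]
\end{proof}

\subsection{The dynamics and the Ward identity}

The vector field \eqref{flow} is Lipschitz on bounded subsets of
$\ell^\infty$ and preserves the length of each spin. So it defines a
global flow, which commutes with lattice symmetries and with $SO(3)$. If
the spins outside a finite set $\Lambda$ are kept fixed, the resulting
flow preserves volume and energy, hence every Gibbs state. By iteration
of the integral equation, it differs from $\Phi^t$ by at most
$C(C|t|)^n/n!$ at distance $n$ from the complement of $\Lambda$.
Therefore $\Phi^t$ preserves $\mu_\beta$. For every polynomial $F$ in the
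spins, $\dot F$ exists and is a polynomial, and
$\norm{\Delta_tF}\leq t\|\dot F\|$. Summation by parts gives the
conservation law
\begin{equation}
\label{conservation}
\dot S^3(f)=J(\nabla f).
\end{equation}

Let $\partial_f=\sum_xf(x)\,\partial/\partial\phi_x$ be the generator of
the rotation of each $S_x$ about $e_3$ with speed $f(x)$. Then
$\partial_fH=J(\nabla f)$, and
\begin{equation}
\label{dJ}
\partial_fJ_{xy}=(f(y)-f(x))(S_x^1S_y^1+S_x^2S_y^2).
\end{equation}
Integrating by parts conditionally on the spins outside the support of
$f$, we get the Ward identity: for every polynomial $F$,
\begin{equation}
\label{ward}
\av{\partial_fF}=\beta\av{F\,J(\nabla f)}.
\end{equation}
Let $X=J(\nabla f)$. By \eqref{dJ},
$|\partial_fX|\leq\norm{\nabla f}_2^2$. Taking $F=X^3$ in \eqref{ward}
gives $\beta\av{X^4}\leq3\norm{\nabla f}_2^2\av{X^2}$. With Proposition
\ref{prop_state}(4) and rotation invariance, we obtain
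\begin{equation}
\label{speed}
\|\dot S^\alpha(f)\|_{L^4}\leq C\norm{\nabla f}_2 .
\end{equation}

The next lemma is the link with the Green--Kubo integral. Let
$w_R=1_{\Lambda_R}/|\Lambda_R|$.

\begin{lem}
\label{lem_increment}
For every $h$, we have
\[
\norm{\Delta_tS^\alpha(w_R*h)}\leq
\norm{\nabla h}_1\bigl(2t\sigma_R(t)/|\Lambda_R|\bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
We may take $\alpha=3$. By \eqref{conservation},
\[
\dot S^3(w_R*h)=\sum_{z,i}\nabla_ih(z)\,\frac1{|\Lambda_R|}
\sum_{x\in z+\Lambda_R}J_{x,x+e_i}.
\]
Each inner sum is the image of $|\Lambda_R|^{1/2}\mathcal J_R$ under a
lattice symmetry. Integrate in time and use the triangle inequality.
\end{proof}

\subsection{The susceptibility}

\begin{lem}
\label{lem_simon}
If $\chi=\infty$, then $\chi_\ell\geq\ell/(3\beta)$ for all $\ell$. If
$\chi<\infty$, then $\chi_\ell\geq\chi/2$ for $\ell\geq6\beta\chi$. The
set of $\beta$ such that $\chi=\infty$ is closed and nonempty, and its
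minimum $\beta_c$ is positive.
\end{lem}

\begin{proof}
We follow Aizenman and Simon \cite{as}. Let $r\geq1$ and $|x|>r$. Apply
\eqref{ward} with $f=1_{\Lambda_r}$ and $F=S_0^2S_x^1$, and then
\eqref{dunlop}. Summing over neighbors $y\in\Lambda_r$,
$z\notin\Lambda_r$, we get
\[
G(x)=\beta\sum_{y,z}\av{S_0^2S_x^1(S_y^2S_z^1-S_y^1S_z^2)}
\leq\beta\sum_{y,z}G(y)G(x-z).
\]
Moreover $\beta\sum_{y,z}G(y)\leq q_r:=3\beta(\chi_r-\chi_{r-1})$. If
$q_r<1$ for some $r$, iteration shows that $G$ decays exponentially. So
$\chi=\infty$ forces $q_r\geq1$ for all $r$, which is the first claim. If
$\chi<\infty$ and $\ell\geq6\beta\chi$, there is $r\leq\ell$ with
$q_r\leq1/2$, and summing over $x$ gives $\chi-\chi_r\leq\chi/2$.

Let $G^+(x)$ be the expectation of $S_0^3S_x^3$ under $\mu^+$. By the
monotonicity in $W$ established above, $G^+(x)$ is an infimum of
continuous functions of $\beta$. For the same reason, $G^+$ dominates $G$
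and the two-point function of every limit of periodic states. Also
$G^+\leq3G$, since the other two components have nonnegative correlations
under $\mu^+$. If $\chi<\infty$ at $\beta_0$, choose $r$ with $q_r<1/3$.
By upper semicontinuity of $G^+$, we have $q_r<1$ for $\beta$ near
$\beta_0$. Hence $\{\chi<\infty\}$ is open. It contains all small
$\beta$, for which $q_1<1$. It does not contain large $\beta$, for which
the periodic states have long range order \cite{fss}.
\end{proof}

We will need scales that carry a definite part of $\chi_\ell$. Put
\[
m_\ell=\ell^{-2}\sum_{x\in\Lambda_\ell}|x|^2G(x).
\]

\begin{lem}
\label{lem_scales}
Under \eqref{Heta}, there are arbitrarily large $\ell$ such that
$\chi_\ell\geq c\,\ell^{2-\eta}$ and $m_\ell\geq\chi_\ell/32$.
\end{lem}

\begin{proof}
Take a large $L$ with $\chi_L\geq cL^{2-\eta}$, and let $\ell$ maximize
$\chi_r/\sqrt r$ over $1\leq r\leq L$. Then
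$\chi_\ell/\sqrt\ell\geq cL^{3/2-\eta}$. This gives the first inequality,
and shows that $\ell\to\infty$ with $L$. By maximality,
$\chi_{\lfloor\ell/4\rfloor}\leq\chi_\ell/2$, which gives the second one.
\end{proof}

\section{Proof of the main lemma}
\label{sec_lemma}

A \emph{vector observable of range $\ell$} is a triple $Q=(Q_1,Q_2,Q_3)$
of bounded real functions of the spins in $\Lambda_\ell$ such that
$Q_v:=\sum_iv_iQ_i$ satisfies
\[
\vartheta_vQ_v=-Q_v\qquad\text{for every }v\in\boV .
\]
For an observable $F$ and $\psi:\Z^3\to\C$, write
$F[\psi]=\sum_z\psi(z)\tau_zF$.

\begin{lem}[Main Lemma]
\label{main_lemma}
Consider a probability measure which is invariant under lattice
symmetries and reflection positive for all $v\in\boV$. If $Q$ is a vector
observable of range $\ell\geq1$, then, for all $\psi$ and $i$,
\[
\norm{Q_i[\psi]}^2\leq C\ell^3\norm\psi_2^2\,\max_j\norm{Q_j}^2 ,
\]
where $C$ is a universal constant.
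\end{lem}

No decay of correlations is assumed. The idea is that an observable which
is odd under a reflection is negatively correlated with its distant
translates in the normal direction. For an upper bound, this is as good
as independence. It gives one direction, and the vector structure lets us
change direction twice. The transfer operator of Step 1 is standard. It
is used along axes and diagonals for the two-point function in
\cite{adc}, for example.

In the first three steps, we fix $v\in\boV$ and write $F=Q_v$,
$\vartheta=\vartheta_v$, $\tau=\tau_{2v}$ and
$P=\{z\in\Z^3:z\cdot v=0\}$.

\medskip
\emph{Step 1: There are a real Hilbert space, a self-adjoint operator
$0\leq\boT\leq I$ on it and, for each real test function $f$ supported in
$P$, a vector $X_f$ of norm at most $\norm{F[f]}$, such that}
\begin{equation}
\label{transfer}
\av{F[f]\cdot\tau^nF[f']}=-\bigl(X_f,\boT^{|n|-2\ell}X_{f'}\bigr)
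\qquad\text{for }|n|\geq2\ell .
\end{equation}

\begin{proof}
On bounded real functions of the spins in $\{x\cdot v\geq0\}$, the form
$(X,Y)=\av{\vartheta X\cdot Y}$ is symmetric and nonnegative, and
$(X,X)\leq\norm X^2$. Take the associated Hilbert space. As
$\vartheta\tau_v=\tau_v^{-1}\vartheta$, the operator $\tau_v$ is
symmetric for this form. The sequence $(\tau_v^nX,\tau_v^nX)$ is
log-convex, by the Cauchy--Schwarz inequality, and bounded. So it is
nonincreasing, and $\tau_v$ is a contraction. Let $\boT$ be its square.

The function $F[f]$ depends on the spins in
$\{|x\cdot v|\leq\ell\,v\cdot v\}$, so $X_f=\tau^\ell F[f]$ depends on the
spins in the half-space. Since $\vartheta$ fixes $P$ pointwise and $F$ is
odd, $\vartheta X_f=-\tau^{-\ell}F[f]$. This gives \eqref{transfer} for
$n\geq2\ell$. For $n\leq-2\ell$, exchange $f$ and $f'$.
\end{proof}

\emph{Step 2: If $(f_n)$ is a finite family of real test functions
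supported in $P$, then}
\[
\Bigl\|\sum_n\tau^nF[f_n]\Bigr\|^2\leq24\,\ell\sum_n\norm{F[f_n]}^2 .
\]

\begin{proof}
For $\lambda\in[0,1]$, set
\[
k_n(\lambda)=\begin{cases}
\lambda^{|n|-2\ell}&\text{if }|n|\geq4\ell,\\
\lambda^{2\ell}\bigl(1+(4\ell-|n|)(1-\lambda)\bigr)&\text{if }|n|\leq4\ell .
\end{cases}
\]
On $n\geq0$, this sequence is nonnegative, nonincreasing and convex.
Hence it is a nonnegative combination of a constant and of the triangles
$(N-|n|)_+$, and it is positive definite on $\Z$. By the spectral
theorem,
\[
\sum_{m,n}\bigl(X_{f_m},k_{n-m}(\boT)X_{f_n}\bigr)\geq0 .
\]
Add this quantity to
\[
\Bigl\|\sum_n\tau^nF[f_n]\Bigr\|^2
=\sum_{m,n}\av{F[f_m]\cdot\tau^{n-m}F[f_n]}.
\]
By \eqref{transfer}, the terms with $|n-m|\geq4\ell$ cancel. With
$y=2\ell(1-\lambda)$, we have $k_n(\lambda)\leq e^{-y}(1+2y)\leq2$. So
each remaining term is at most $3\norm{F[f_m]}\norm{F[f_n]}$, and there
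are fewer than $8\ell$ of them for each $m$.
\end{proof}

\emph{Step 3: Write $\psi^k(z)=e^{ik\cdot z}\psi(z)$ for $k\in\R^3$. For
every $\psi$,}
\begin{equation}
\label{one_direction}
\norm{Q_v[\psi]}^2\leq96\,\ell\int_0^{2\pi}\norm{Q_v[\psi^{sv}]}^2
\frac{{\rm d}s}{2\pi}.
\end{equation}

\begin{proof}
By Parseval's identity, the integral equals
$\sum_{n\in\Z}\|F[\psi1_{\{z\cdot v=n\}}]\|^2$. As $F$ is real, the real
and imaginary parts of $\psi$ contribute separately to both sides, so we
may assume that $\psi$ is real. The subgroup $P\oplus2\Z v$ has index $2$
or $4$, and its cosets are unions of layers $\{z\cdot v=n\}$. By
translation invariance, Step 2 applies to the restriction of $\psi$ to
each coset. Adding up the cosets costs a factor at most $4$.
\end{proof}

\emph{Step 4: Conclusion.}

\begin{proof}
A plane through the origin contains at most four of the nine vectors of
$\boV$. So $\boV$ is not contained in a union of two such planes. In
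other words, the vectors of $\boV$ lying outside any given proper
subspace span $\R^3$.

Apply \eqref{one_direction} with $v_1=e_i$. In the integral, write $v_1$
as a linear combination of vectors $v_2\in\boV$ which are not parallel to
$v_1$. This expresses $Q_{v_1}$ as the same combination of the $Q_{v_2}$,
and we apply \eqref{one_direction} to each of them. Then write $v_2$ as a
combination of vectors $v_3\in\boV$ outside the span of $v_1$ and $v_2$,
and apply \eqref{one_direction} a third time. We obtain
\[
\norm{Q_i[\psi]}^2\leq C\ell^3\sum_{v_2,v_3}\int_{[0,2\pi]^3}
\norm{Q_{v_3}[\psi^{s_1v_1+s_2v_2+s_3v_3}]}^2\frac{{\rm d}s}{(2\pi)^3},
\]
where $v_1,v_2,v_3$ are linearly independent in each term. The integers
$z\cdot v_1$, $z\cdot v_2$, $z\cdot v_3$ then determine $z$. By
Parseval's identity, each integral equals
$\norm\psi_2^2\norm{Q_{v_3}}^2$.
\end{proof}

\section{Proof of the main theorem}
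\label{sec_main}

Fix $\ell\geq1$ and write $M=M_\ell$. Our slow observable measures the
twist of the magnetization across a box of size $\ell$. Let
\[
g(x)=(w_\ell*1_{\Lambda_\ell})(x)
=\prod_{i=1}^3\Bigl(1-\frac{|x_i|}{2\ell+1}\Bigr)_+,\qquad
g_i=x_ig=2w_\ell*(x_i1_{\Lambda_\ell}),
\]
and
\[
Q_i=S^1(g)S^2(g_i)-S^2(g)S^1(g_i)=\sum_{x,y}g(x)g(y)\,y_i\,J_{xy}.
\]
For $R\geq\ell$, let
\[
h_R=w_R*(x_11_{\Lambda_{4R}}),\qquad A_R=S^3(h_R).
\]
The function $g$ is supported in $\Lambda_{2\ell}$, and $h_R(x)=x_1$ on
$\Lambda_{3R}$. Since $\norm{\nabla(x_11_{\Lambda_{4R}})}_1\leq CR^3$,
Lemma \ref{lem_increment} gives
\begin{equation}
\label{incA}
\norm{\Delta_tA_R}\leq C\bigl(R^3t\,\sigma_R(t)\bigr)^{1/2}.
\end{equation}

\begin{lem}
\label{lem_twist}
The triples $(Q_i)$ and $(\dot Q_i)$ are vector observables of range
$3\ell$, with
\[
\norm{Q_i}\leq C\ell M^2,\qquad\|\dot Q_i\|\leq C\ell^{3/2}M .
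\]
Moreover, for every $z\in\Lambda_R$,
\begin{equation}
\label{overlap}
\langle\dot A_R\cdot\tau_zQ_1\rangle
=\av{J(\nabla h_R)\cdot\tau_zQ_1}\geq c\,\ell^5m_\ell .
\end{equation}
\end{lem}

\begin{proof}
The reflection $\vartheta_v$ preserves $g$ and changes the sign of
$v\cdot y$. So $(Q_i)$ is a vector observable. The same holds for
$(\dot Q_i)$, since the flow commutes with $\vartheta_v$. We have
$\norm g_\infty\leq1$, $\norm{g_i}_\infty\leq2\ell$,
$\norm{\nabla g}_2\leq C\ell^{1/2}$ and
$\norm{\nabla g_i}_2\leq C\ell^{3/2}$. The two norm estimates follow from
H\"older's inequality, Lemma \ref{lem_moments} and \eqref{speed}.

On the support of $\tau_zQ_1$ we have $h_R(x)=x_1$. By \eqref{ward} and
\eqref{dJ}, and then by exchanging $x$ and $y$,
\begin{align*}
\beta\av{J(\nabla h_R)\cdot\tau_zQ_1}
&=2\sum_{x,y}g(x)g(y)\,y_1(y_1-x_1)\,G(y-x)\\
&=\sum_{x,y}g(x)g(y)(y_1-x_1)^2G(y-x)\\
&=\sum_x(g*g)(x)\,x_1^2\,G(x).
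\end{align*}
All terms of the last sum are nonnegative. As $g\geq1/8$ on
$\Lambda_\ell$, we have $g*g\geq\ell^3/64$ on $\Lambda_\ell$. By
symmetry, $\sum_{\Lambda_\ell}x_1^2G(x)\geq\ell^2m_\ell/3$.
\end{proof}

The next estimate holds at every temperature and on every scale.

\begin{prop}
\label{prop_main}
For all $R\geq\ell\geq1$,
\[
\max_{t\leq\ell\sqrt{\chi_\ell}}\sigma_R(t)\geq
c\,m_\ell^2\,\chi_\ell^{-3/2}.
\]
The same bound holds for every limit point $\sigma$.
\end{prop}

\begin{proof}
Let $T=\ell\sqrt{\chi_\ell}=M/\sqrt\ell$, and let $\sigma^*$ be the
maximum to be estimated. Put $Q=Q_1[1_{\Lambda_R}]$. The main lemma,
applied to $(Q_i)$ and to $(\dot Q_i)$, gives
\[
\norm Q\leq CR^{3/2}\ell^{5/2}M^2,\qquad
\|\dot Q\|\leq CR^{3/2}\ell^3M .
\]
Apply Theorem \ref{thm_flow} to $A_R$ and $Q$, using \eqref{overlap},
\eqref{incA} and $\norm{\Delta_tQ}\leq t\|\dot Q\|$. The sum over $j$ is
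geometric, and we find
\begin{align*}
cR^3\ell^5m_\ell
&\leq C(R^3\sigma^*)^{1/2}\bigl(T^{-1/2}\norm Q+T^{1/2}\|\dot Q\|\bigr)\\
&\leq CR^3\sqrt{\sigma^*}\,\ell^{11/4}M^{3/2}
=CR^3\sqrt{\sigma^*}\,\ell^5\chi_\ell^{3/4}.
\end{align*}
This is the bound for $\sigma_R$. It passes to locally uniform limits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
(1) Assume \eqref{Heta}, which holds with $\eta=1$ when $\chi=\infty$.
Take $\ell$ as in Lemma \ref{lem_scales}, and $T=\ell\sqrt{\chi_\ell}$.
Since $\ell\leq C\chi_\ell^{1/(2-\eta)}$, Proposition \ref{prop_main}
provides $t\leq T$ with
\[
\sigma(t)\geq c\sqrt{\chi_\ell}\geq c\,T^{\frac{2-\eta}{4-\eta}}
\geq c\,t^{\frac{2-\eta}{4-\eta}}.
\]
These times tend to infinity with $\ell$, because
$\sigma(t)\leq t/(2\beta)$.

For the other two statements, let $L\geq2$ be a power of $2$ with
$\chi_L\geq1$. As $G(0)=1/3$, one of the shells
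$\{\ell/2<|x|\leq\ell\}$, $\ell=1,2,4,\ldots,L$, contributes at least
$c\chi_L/\log L$ to $\chi_L$. For this $\ell$ we have
$m_\ell\geq c\chi_L/\log L$, and Proposition \ref{prop_main} gives
\begin{equation}
\label{all_scales}
\max_{s\leq L\sqrt{\chi_L}}\sigma(s)\geq c\sqrt{\chi_L}/(\log L)^2 .
\end{equation}

(2) Let $\chi=\infty$. For large $t$, let $L$ be the largest power of $2$
with $L\sqrt{\chi_L}\leq t$. By Lemma \ref{lem_moments},
$|\Lambda_L|\chi_{2L}\leq\|S^3(1_{\Lambda_{3L}})\|^2\leq CL^3\chi_L$, so
$\chi_{2L}\leq C\chi_L$. By Lemma \ref{lem_simon}, $L\leq C\chi_L$. Hence
$t<2L\sqrt{\chi_{2L}}\leq C\chi_L^{3/2}$, and \eqref{all_scales} gives
the claim.

(3) Let $L\geq2$ be the smallest power of $2$ with $L\geq6\beta\chi$.
Then $\chi_L\geq\chi/2\geq1$ by Lemma \ref{lem_simon}, and
$\log L\leq C\log\chi$. Apply \eqref{all_scales}.
\end{proof}

\section{The exponent of dynamic scaling}
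\label{sec_sharp}

The bound $\norm{\Delta_tQ}\leq t\|\dot Q\|$ used above is wasteful. If
the current decorrelates, then the block spins move more slowly than this
bound allows, and so does their product. For $R=\ell$, the same function
$\sigma_\ell$ controls all the increments, and we can use this gain.

\begin{lem}
\label{lem_product}
Let $\theta\in(0,1)$, and let $\Delta_t$ be the increment of any flow
preserving $\mu_\beta$. Assume that, for $\alpha=1,2$,
\[
\norm{\Delta_tS^\alpha(g)}\leq M\delta,\qquad
\norm{\Delta_tS^\alpha(g_1)}\leq\ell M\delta .
\]
Then $\norm{\Delta_tQ_1}\leq C_\theta\,\ell M^2\delta^\theta$.
\end{lem}

\begin{proof}
The function $Q_1/(\ell M^2)$ is a difference of two products $XY$, where
$\norm{\Delta_tX},\norm{\Delta_tY}\leq\delta$. By Lemma
\ref{lem_moments}, $X$ and $Y$ are bounded in every $L^p$, uniformly in
$\ell$. Write $\Delta_t(XY)=X\,\Delta_tY+(Y+\Delta_tY)\,\Delta_tX$. With
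$p=2(2-\theta)/(1-\theta)$, H\"older's inequality gives
\[
\norm{X\,\Delta_tY}\leq\norm X_{L^p}\norm{\Delta_tY}^\theta
\norm{\Delta_tY}_{L^p}^{1-\theta}\leq C_\theta\delta^\theta .
\]
The other term is estimated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sharp}]
Let $a=2/(5-\eta)\leq1/2$ and
\[
\epsilon(t)=t^{a-1}\sup_R\sigma_R(t).
\]
Suppose that $\epsilon(t)\to0$ as $t\to\infty$. Since
$\sigma_R(t)\leq t/(2\beta)$, the function $\epsilon$ is bounded on
$(0,\infty)$.

Take $\ell$ as in Lemma \ref{lem_scales}, and put
\[
T=M,\qquad A=\frac{A_\ell}{\ell M},\qquad Q=\frac{Q_1}{\ell M^2}.
\]
By Lemma \ref{lem_twist}, $\norm Q\leq C$ and
$\langle\dot AQ\rangle\geq c\,\ell^3\chi_\ell/M^3=c/T$. Since
$M^2\geq c\,\ell^{5-\eta}$, we have $\ell\leq CT^a$. Therefore
\[
\frac{\ell\,t\,\sigma_\ell(t)}{M^2}\leq C\delta(t)^2,
\qquad\text{where }\delta(t)^2=\epsilon(t)(t/T)^{2-a}.
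\]
We have $\norm{\nabla1_{\Lambda_\ell}}_1\leq C\ell^2$ and
$\norm{\nabla(x_11_{\Lambda_\ell})}_1\leq C\ell^3$. So Lemma
\ref{lem_increment} and \eqref{incA} give
\begin{equation}
\label{three}
\begin{gathered}
\norm{\Delta_tS^\alpha(g)}\leq CM\delta(t),\qquad
\norm{\Delta_tS^\alpha(g_1)}\leq C\ell M\delta(t),\\
\norm{\Delta_tA}\leq C\delta(t).
\end{gathered}
\end{equation}
By Lemma \ref{lem_product}, $\norm{\Delta_tQ}\leq C\delta(t)^{1/2}$. As
$\frac32(2-a)>2$, this contradicts Corollary \ref{cor_flow}, and the
first assertion is proved.

If $\sup_R|C_R(t)|$ were $o(t^{-a})$, then, as it is bounded,
$\sup_R\sigma_R(t)$ would be $o(t^{1-a})$. This proves the second
assertion. The last one follows from $(H_1)$ and
$|C_R(t)|\leq\sum_x|\av{J_{0,e_1}\cdot J_{x,x+e_1}\circ\Phi^t}|$.
\end{proof}

\section{Application to the antiferromagnet}
\label{sec_af}

The antiferromagnet has energy $-H$. Write
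$(-1)^x=(-1)^{x_1+x_2+x_3}$. The change of variables
$S_x\mapsto(-1)^xS_x$ turns its Gibbs states into those of the
ferromagnet, and its Hamiltonian flow into the flow $\Psi^t$ given by
\[
\dot S_x=(-1)^x\sum_{y\sim x}S_y\times S_x .
\]
This flow preserves $\mu_\beta$ and commutes with $SO(3)$, for the same
reasons as $\Phi^t$. The order parameter is no longer conserved, which
changes the exponent. Let
\[
\kappa(t)=\sup_{\norm\psi_2\leq1}
\bigl|\av{J(\psi)\cdot J(\psi)\circ\Psi^t}\bigr|\leq1/\beta .
\]

\begin{thm}
\label{thm_af}
If \eqref{Heta} holds with $\eta<1$, then
\[
\limsup_{t\to\infty}\ t^{2/(3-\eta)}\kappa(t)>0 .
\]
\end{thm}

For $\eta=0$, this is the tail $t^{-2/3}$ which corresponds to the
predicted dynamic exponent $z=3/2$ (model G in \cite{hh}). Unlike the
previous theorems, this one has no unconditional case at $\beta_c$, since
Lemma \ref{lem_simon} only gives $\eta=1$.

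\begin{proof}
Increments and derivatives now refer to $\Psi^t$. With
$\tilde f(x)=(-1)^xf(x)$, Equation \eqref{conservation} becomes
$\dot S^3(f)=J(\nabla\tilde f)$. Hence
\[
\norm{\Delta_tS^\alpha(f)}^2\leq2\|\nabla\tilde f\|_2^2\,V(t),\qquad
V(t)=\int_0^t(t-s)\kappa(s)\dd s .
\]
Let $a=2/(3-\eta)<1$, and suppose that $\kappa(t)=o(t^{-a})$. Then
$\epsilon(t)=t^{a-2}V(t)$ is bounded and tends to $0$ at infinity.

Take $\ell$ as in Lemma \ref{lem_scales}, and put
\[
T=\frac M\ell,\qquad A=\frac{S^3(\tilde h_\ell)}M,\qquad
Q=\frac{Q_1}{\ell M^2}.
\]
Then $\dot A=J(\nabla h_\ell)/M$, and the inequality in \eqref{overlap}
gives $\langle\dot AQ\rangle\geq c/T$. Since
$T^2=\ell\chi_\ell\geq c\,\ell^{3-\eta}$, we have $\ell\leq CT^a$. So
$\ell^3V(t)/M^2\leq C\delta(t)^2$, where
$\delta(t)^2=\epsilon(t)(t/T)^{2-a}$. Finally,
\[
\|\nabla\tilde g\|_2^2\leq C\ell^3,\qquad
\|\nabla\tilde g_1\|_2^2\leq C\ell^5,\qquad
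\norm{\nabla h_\ell}_2^2\leq C\ell^3,
\]
so the three estimates \eqref{three} hold again. Choose $\theta<1$ with
$(2-a)(1+\theta)>2$. Lemma \ref{lem_product} and Corollary
\ref{cor_flow} give a contradiction.
\end{proof}

\end{document}
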